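\documentclass[reqno,11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ol}[1]{\overline{#1}}
\numberwithin{equation}{section}

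\title[The Tate conjecture for cubic Artin--Schreier Jacobians]{The Tate conjecture in codimension two for cubic Artin--Schreier Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Tate conjecture in codimension two, over every finitely generated field of characteristic $p$, for all powers of the Jacobian of a curve $z^p-z=f(x)$ whose exponents have base-$p$ digit sum at most three. (There is an extra condition on $f$ when $p\equiv 1 \bmod 3$.) The dimension is unbounded and nothing is assumed about monodromy. The cycles are constructed directly in characteristic $p$, by a motivic form of Weyl differencing.

The same construction proves the conjectures of Beauville and Voevodsky in codimension two for these varieties. It also gives, in every characteristic $p$, abelian varieties of unbounded dimension whose monodromy representation contains an adjoint representation, and all of whose powers satisfy the Tate conjecture in every codimension.
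\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Tate conjecture for abelian varieties over function fields of characteristic $p$. The \textbf{weight} of a positive integer is the sum of its digits in base $p$. A nonzero polynomial $f\in k[x]$ is \textbf{cubic} if all its exponents are prime to $p$ and have weight at most three. Its \textbf{cubic part} $f^{(3)}$ is the sum of the terms of weight exactly three. Let $J_f$ be the Jacobian of the smooth projective curve $C_f$ with affine equation
\[
z^p-z=f(x).
\]
It has dimension $(p-1)(\deg f-1)/2$.

We call $f$ \textbf{admissible} if for every $a\in\F_p^\times$ there is a $c\in\ol{k}^\times$ with $f^{(3)}(cx)=af^{(3)}(x)$. Exponents of weight three are congruent to $3$ modulo $p-1$, so every cubic polynomial is admissible when $p\not\equiv1\bmod 3$. For any $p$, it suffices that the exponents of $f^{(3)}$ be congruent to $3$ modulo $3(p-1)$.

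\begin{defn}\label{defCubic}
An abelian variety $A$ over a field $k$ of characteristic $p$ is of \textbf{cubic type} if $A_{\ol{k}}$ is isogenous to an abelian subvariety of
\[
J_{f_1}\times\dots\times J_{f_r}\times E^s,
\]
where $E$ is a supersingular elliptic curve and the $f_i\in\ol{k}[x]$ are admissible cubic polynomials with the same cubic part.
\end{defn}

Every power of an abelian variety of cubic type is again of cubic type. Fix a prime $\ell\neq p$, and let $G_k$ be the absolute Galois group of $k$.

\begin{thm}\label{thmTate}
Let $A$ be an abelian variety of cubic type over a finitely generated field $k$ of characteristic $p$. Then the cycle class map
\[
\CH^2(A)_{\Q_\ell}\to H^4(A_{\ol{k}},\Q_\ell(2))^{G_k}
\]
is surjective. The Tate conjecture also holds for cycles of dimension two on $A$.
\end{thm}

In characteristic two, a hyperelliptic curve of genus $g$ and $2$-rank zero is geometrically of the form $C_f$ with $\deg f=2g+1$. The least integer of weight four is $15$. So Theorem \ref{thmTate} applies, for instance, to all powers of the Jacobian of every such curve of genus at most six.

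The theorem follows from an identity of Chow motives.

\begin{thm}\label{thmMotive}
Let $A$ be an abelian variety of cubic type over an algebraically closed field, and let $E$ be a supersingular elliptic curve. There is an abelian variety $B$ such that
\[
\h^1(A)\otimes\h^1(A)\otimes\h^1(E)\cong\h^1(B)(-1).
\]
\end{thm}

Since the identity holds modulo rational equivalence, it also controls Chow groups. Let $\CH^r_{(s)}(A)$ be the subspace of $\CH^r(A)_\Q$ on which $[n]^*$ acts as $n^{2r-s}$ for all $n$.

\begin{cor}\label{corChow}
Let $A$ be an abelian variety of cubic type and dimension $g$ over an algebraically closed field.
\begin{enumerate}[(i)]
\item We have $\CH^2_{(s)}(A)=0$ for $s<0$.
\item No nonzero element of $\CH^2_{(0)}(A)$ is numerically trivial.
\item Every numerically trivial element of $\CH^2(A)_\Q$ is smash-nilpotent.
\item We have $\CH^g_{(s)}(A)=0$ for $s\ge4$.
\end{enumerate}
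\end{cor}

Parts (i) and (ii) prove Beauville's conjectures \cite{Beauville} in codimension two, and (iii) is Voevodsky's conjecture \cite{Voevodsky} in codimension two.

For the generic cubic polynomial we can treat all codimensions, both for the Jacobian and for the new abelian variety $B$. This needs no admissibility hypothesis.

\begin{thm}\label{thmAdjoint}
Let $p$ be any prime, let $n\ge3$, and set $N=p^n$. There is an abelian variety $B$ over a finitely generated field of characteristic $p$ with the following properties.
\begin{enumerate}[(i)]
\item The geometric monodromy group of $B$ has a simple factor with Lie algebra $\g=\mathfrak{sl}_N$ (for $p$ odd) or $\g=\mathfrak{sp}_N$ (for $p=2$), and $H^1(B)$ contains the adjoint representation $\g$.
\item The Tate conjecture holds in every codimension for every power of $B$.
\item There are Tate classes of codimension two on $B^4$ outside the span of products of divisor classes.
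\end{enumerate}
\end{thm}

\begin{rem}
These results fall short of the Tate conjecture for all abelian varieties over function fields. Cubic type is a special condition, and for an arbitrary variety of cubic type we do not treat codimensions $3$ through $g-3$.
\end{rem}

\subsection*{Prior work on the Tate and Beauville conjectures}

For divisors on abelian varieties in characteristic $p$, the conjecture is due to Tate, Zarhin and Mori \cite{Tate,Zarhin76,MB}. Over finite fields, Broe proved it for fourfolds \cite{Broe}, and Li for fivefolds and for powers of fourfolds \cite{Li1,Li2}. The Hodge conjecture for CM abelian varieties \cite{OAI}, together with a theorem of Milne \cite{Milne}, now gives it for all abelian varieties over finite fields. Theorem \ref{thmTate} is therefore of interest only in positive transcendence degree. There, Broe and Jiang have settled the case of fourfolds \cite{BJ}.

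In higher codimension, the main tool in these works is the specialization of cycles from characteristic zero. Over function fields this meets an obstacle. The simple factors of the Mumford--Tate group of a complex abelian variety act through minuscule representations. Zarhin conjectured the same for monodromy groups in characteristic $p$ \cite{Zarhin85}, but examples of B\"ultel \cite{Bultel}, and others coming from the work of Katz \cite{KatzESDE}, show that this is false. As explained in \cite[Section 1]{BJ}, such a variety has no lift for which even the weak Mumford--Tate conjecture holds. The adjoint representation is not minuscule, so the varieties of Theorem \ref{thmAdjoint} are of this kind. The existence of non-minuscule monodromy is not new. What the theorem adds is the algebraicity of the resulting Tate classes.

Beauville's conjectures are known for supersingular abelian varieties \cite{Fakhruddin}, and over $\ol{\F}_p$ they follow from the Tate conjecture \cite{Kahn}. We know of no earlier example of a non-supersingular abelian variety all of whose powers satisfy Corollary \ref{corChow}(i) and (ii) over every extension of the ground field.

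\subsection*{Sketch of the proof of Theorem \ref{thmTate}}

The motive $\h^1(E)\otimes\h^1(E)$ is a sum of copies of $\one(-1)$. Squaring Theorem \ref{thmMotive} therefore exhibits $\h^4(A)(2)$ as a summand of $\h^2(B\times B)(1)$. This turns cycles of codimension two on $A$ into divisors on $B\times B$. An auxiliary supersingular elliptic curve is cancelled in a similar way at the end of \cite{Broe}.

Theorem \ref{thmMotive} is suggested by Weyl differencing. For an additive character $\psi$ of a finite field,
\[
\Bigl|\sum_x\psi(f(x))\Bigr|^2=\sum_h\sum_x\psi\bigl(f(x)-f(x+h)\bigr).
\]
If $f$ is cubic, each inner sum is a quadratic Gauss sum. Geometrically, a finite quotient of $C_f\times C_f$ is swept out by the supersingular curves of van der Geer and van der Vlugt \cite{GV}. After multiplying by one more supersingular curve, we obtain threefolds swept out by surfaces on which all zero-cycles are torsion. The argument of Bloch and Srinivas \cite{BS} and Kimura's nilpotence theorem \cite{Kimura} then produce $B$. No case of the Hodge conjecture in higher codimension is used.

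\subsection*{Structure of the paper}

Section \ref{secNotation} fixes notation and lists the facts we quote. Section \ref{secZero} gives a criterion, in terms of zero-cycles, for a motive to be a twist of some $\h^1(B)$. Section \ref{secDiff} verifies the criterion for Artin--Schreier curves. Section \ref{secProof} proves Theorems \ref{thmMotive} and \ref{thmTate}, and Section \ref{secChow} proves Corollary \ref{corChow}. Section \ref{secGeneric} proves Theorem \ref{thmAdjoint}.

\section{Notation and conventions}\label{secNotation}

All ground fields have characteristic $p$. Unless otherwise stated, $k$ is algebraically closed. The letter $E$ denotes a fixed supersingular elliptic curve. From now on, Chow groups have rational coefficients.

\subsection{Chow motives}
We use contravariant Chow motives with rational coefficients \cite{Scholl}, and set $\CH^r(M)=\Hom(\one(-r),M)$. For an abelian variety $A$ of dimension $g$, write $\h(A)=\bigoplus\h^w(A)$ for the Deninger--Murre decomposition \cite{DM,Kunnemann}. Then $\h^w(A)$ is a summand of $\h^1(A)^{\otimes w}$, and
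\[
\h^{2g-w}(A)\cong\h^w(A)(w-g),\qquad \CH^r_{(s)}(A)=\CH^r(\h^{2r-s}(A)).
\]
We use the following standard facts.
\begin{enumerate}[(M1)]
\item A summand of $\h^1(A)$ is isomorphic to $\h^1(A')$ for an abelian variety $A'$. If $C$ is a curve with Jacobian $J$, then $\h^1(C)\cong\h^1(J)$. Every $\h^1(A)$ is a summand of some $\h^1(C)$ \cite{Scholl,Kunnemann}.
\item The motive of a smooth projective surface $S$ has a summand $\h^3(S)$ with realization $H^3(S)$. It is isomorphic to $\h^1(P)(-1)$ for an abelian variety $P$ \cite{Murre,Scholl}.
\item A homologically trivial endomorphism of a summand of the motive of a product of curves is nilpotent \cite{Kimura}.
\item We have $\h^1(E)\otimes\h^1(E)\cong\one(-1)^{\oplus4}$, and every supersingular abelian variety is isogenous to a power of $E$ \cite{Fakhruddin,Oort}.
\end{enumerate}
The isomorphism in (M4) also follows from (M3): the four-dimensional algebra $\End(E)_\Q$ splits off $\one(-1)^{\oplus 4}$, and the complement has no cohomology.

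\subsection{Divisors}
Let $A$ be an abelian variety over a finitely generated field $k$ of characteristic $p$. Then
\begin{equation}\label{eqDivisors}
\CH^1(A)\otimes\Q_\ell\to H^2(A_{\ol k},\Q_\ell(1))^{G_k}\quad\text{is surjective}
\end{equation}
by \cite{Tate}, \cite{Zarhin76} and \cite[Th\'eor\`eme XII.2.5]{MB}.

\subsection{Artin--Schreier varieties}
For $F\in k[x_1,\dots,x_m]$, let $X_F\subset\A^{m+1}$ be the smooth affine hypersurface $z^p-z=F$. The group $\F_p$ acts on it by translating $z$. Adding $R^p-R$ to $F$, for a polynomial $R$, does not change $X_F$ up to equivariant isomorphism.

Any polynomial in one variable can be modified in this way to become \textbf{reduced}, meaning that all its exponents are prime to $p$. Reduction removes the constant term and divides exponents by powers of $p$, so it does not increase weights.

If $f$ is reduced and nonzero, then $X_f=C_f\smallsetminus\{\infty\}$ for a single point $\infty$, which is fixed by $\F_p$. The quotient $C_f/\F_p$ is $\mathbb{P}^1$, so $\h^1(C_f)^{\F_p}=0$.

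\section{Zero-cycles on products of curves}\label{secZero}

Let $C_1,\dots,C_m$ be connected smooth projective curves over $k$, with points $\infty_i\in C_i$. Use these points to define the motives $\h^1(C_i)$. Set
\[
Y=\prod_i C_i,\qquad Y^\circ=\prod_i(C_i\smallsetminus\{\infty_i\}).
\]

\begin{lem}\label{lemAffine}
Restriction induces an isomorphism $\CH^m(\bigotimes_i\h^1(C_i))\cong\CH_0(Y^\circ)$. It is equivariant for automorphisms of the pointed curves $(C_i,\infty_i)$.
\end{lem}

\begin{proof}
The projector $\pi$ defining $\bigotimes\h^1(C_i)$ sends a point $(x_1,\dots,x_m)$ to the exterior product of the cycles $[x_i]-[\infty_i]$. Let $W\subset\CH_0(Y)$ be the span of the points of $Y\smallsetminus Y^\circ$. Then $\pi$ kills $W$, and $1-\pi$ has image in $W$. Hence $W=\ker\pi$. By the localization sequence, $\CH_0(Y)/W=\CH_0(Y^\circ)$.
\end{proof}

The next lemma is a form of the decomposition of the diagonal of \cite{BS}.

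\begin{lem}\label{lemCriterion}
Let $m=3$, and let $M$ be a summand of $\h^1(C_1)\otimes\h^1(C_2)\otimes\h^1(C_3)$. Suppose that $\CH^3(M_\Omega)=0$ for every algebraically closed field $\Omega\supseteq k$. Then $M\cong\h^1(B)(-1)$ for an abelian variety $B$ over $k$.
\end{lem}

\begin{proof}
Let $\pi\in\CH^3(Y\times Y)$ be the projector defining $M$, and let $\eta$ be the generic point of $Y$. The restriction of $\pi$ to $\eta\times Y$ is the zero-cycle $\pi_*[\eta]\in\CH^3(M_{k(Y)})$. Chow groups with rational coefficients inject under algebraic extensions of the ground field, so this cycle is zero. Hence $\pi$ is represented by a cycle on $Z\times Y$, for some divisor $Z\subset Y$.

By \cite{deJong}, there is a smooth projective surface $S$, possibly disconnected, and a morphism $j\colon S\to Y$ with image $Z$. Then $\pi=(j\times\mathrm{id})_*\gamma$ for some $\gamma\in\CH^2(S\times Y)$. In other words, $\pi=\gamma\circ j^*$, and the identity of $M$ factors through $\h(S)$.

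The realization of $M$ lies in degree three. Therefore the composite
\[
M\to\h(S)\to\h^3(S)\to\h(S)\to M
\]
still acts as the identity on cohomology. By (M3) it is an automorphism. So $M$ is a summand of $\h^3(S)$, and we conclude by (M2) and (M1).
\end{proof}

\section{Differencing}\label{secDiff}

The following lemma is essentially due to van der Geer and van der Vlugt \cite{GV}. We recall the proof, since we need it over arbitrary ground fields. A curve of genus zero counts as supersingular.

\begin{lem}\label{lemQuadratic}
If $Q\in k[x]$ is nonzero and reduced, and its exponents have weight at most two, then $C_Q$ is supersingular.
\end{lem}

\begin{proof}
The curves $C_Q$ with $\deg Q$ fixed form a smooth projective family over an open subset of an affine space over $\F_p$. The supersingular locus is closed, so we may assume that $Q\in\F_q[x]$.

Let $\psi$ be a nontrivial character of $\F_p$. The function $x\mapsto\Tr_{\F_{q^r}/\F_p}Q(x)$ is a polynomial of degree at most two on the $\F_p$-vector space $\F_{q^r}$. So $\sum_x\psi(\Tr Q(x))$ is a quadratic Gauss sum. Its square is either zero, or a root of unity times $q^rp^i$ with $i\geq0$.

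Up to sign, these sums for $r\ge1$ are the power sums of the Frobenius eigenvalues on an eigenspace of $\F_p$ in $H^1(C_Q)$. Their divisibility shows that all slopes are at least $1/2$. By Poincar\'e duality, all slopes equal $1/2$.
\end{proof}

Let $D$ be the curve $z^p-z=w^{p+1}$. It is supersingular and has positive genus, so $\h^1(D)$ is a nonempty sum of copies of $\h^1(E)$.

\begin{lem}\label{lemSurface}
If the positive exponents of $Q\in k[x]$ have weight at most two, then
\[
\CH_0(X_{Q(x)+w^{p+1}})=0.
\]
\end{lem}

\begin{proof}
Adding the $z$-coordinates gives a finite surjection $X_Q\times X_{w^{p+1}}\to X_{Q(x)+w^{p+1}}$. It is thus enough to treat the source, and we may assume that $Q$ is reduced.

If $Q=0$, then $X_Q$ is a disjoint union of affine lines, and the claim is clear. Otherwise Lemma \ref{lemAffine} identifies the group with $\CH^2(\h^1(C_Q)\otimes\h^1(D))$. By Lemma \ref{lemQuadratic} and (M4), this is a sum of copies of $\CH^2(\one(-1))=0$.
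\end{proof}

Now let $f$ and $g$ be cubic polynomials. The group $\F_p^3$ acts on
\[
M=\h^1(C_f)\otimes\h^1(C_g)\otimes\h^1(D).
\]
For $a,b\in\F_p^\times$, put
\[
H_{a,b}=\{(i_1,i_2,i_3)\in\F_p^3: ai_1+bi_2+i_3=0\},\qquad M_{a,b}=M^{H_{a,b}}.
\]
After extending coefficients to $\Q(\zeta_p)$, the motive $M$ decomposes according to the characters of $\F_p^3$. Only characters which are nontrivial on all three factors occur, and each of these is trivial on exactly one $H_{a,b}$. Hence
\begin{equation}\label{eqDecomp}
M=\bigoplus_{a,b\in\F_p^\times}M_{a,b}.
\end{equation}

\begin{prop}\label{propKey}
Suppose that $af^{(3)}(x)+bg^{(3)}(cx)=0$ for some $c\in k^\times$. Then $M_{a,b}\cong\h^1(B)(-1)$ for an abelian variety $B$.
\end{prop}

\begin{proof}
The hypothesis persists over every algebraically closed extension of $k$. So by Lemma \ref{lemCriterion} it suffices to show that $\CH^3(M_{a,b})=0$. Set
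\[
F(x,y,w)=af(x)+bg(y)+w^{p+1}.
\]
The map $z=az_1+bz_2+z_3$ identifies $X_F$ with the quotient of $X_f\times X_g\times X_{w^{p+1}}$ by $H_{a,b}$. By Lemma \ref{lemAffine},
\[
\CH^3(M_{a,b})\cong\CH_0(X_f\times X_g\times X_{w^{p+1}})^{H_{a,b}}\cong\CH_0(X_F).
\]

Let $(x_0,y_0,w_0,z_0)$ be a closed point of $X_F$, and put $h=y_0-cx_0$. The point lies on the closed surface in $X_F$ defined by $y=cx+h$. This surface is $X_{Q(x)+w^{p+1}}$, where
\[
Q(x)=af(x)+bg(cx+h).
\]
If $e=\sum e_ip^i$ is the base-$p$ expansion of $e$, then
\[
(cx+h)^e=\prod_i\bigl((cx)^{p^i}+h^{p^i}\bigr)^{e_i}.
\]
Every term of this product other than $(cx)^e$ has an exponent of smaller weight than $e$. Hence $Q$ has no term of weight greater than three, and its part of weight three is $af^{(3)}(x)+bg^{(3)}(cx)=0$.

By Lemma \ref{lemSurface}, the class of our point vanishes on the surface, and so it vanishes on $X_F$. The point was arbitrary, so $\CH_0(X_F)=0$.
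\end{proof}

\section{Proof of Theorems \ref{thmTate} and \ref{thmMotive}}\label{secProof}

\begin{proof}[Proof of Theorem \ref{thmMotive}]
By (M1), the motives of the form $\h^1(B)(-1)$ are closed under finite sums and summands. With $f_1,\dots,f_r$ as in Definition \ref{defCubic}, it therefore suffices to treat $N_1\otimes N_2\otimes\h^1(E)$, where each of $N_1$ and $N_2$ is $\h^1(E)$ or some $\h^1(C_{f_i})$.

If $N_1$ or $N_2$ is $\h^1(E)$, use (M4). Otherwise the motive is a summand of
\[
\h^1(C_{f_i})\otimes\h^1(C_{f_j})\otimes\h^1(D).
\]
Let $a,b\in\F_p^\times$. The polynomials $f_i$ and $f_j$ are admissible and have the same cubic part, so there is a $c\in k^\times$ with $f_j^{(3)}(cx)=-(a/b)f_i^{(3)}(x)$. Thus Proposition \ref{propKey} applies to every summand in \eqref{eqDecomp}.
\end{proof}

Squaring the isomorphism of Theorem \ref{thmMotive} and using (M4), we get
\[
\h^1(A)^{\otimes4}(-1)^{\oplus4}\cong\h^1(B)^{\otimes2}(-2).
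\]
So $\h^1(A)^{\otimes 4}$ is a summand of $\h^1(B)^{\otimes 2}(-1)$. Tensoring with $\h^1(A)^{\otimes(w-4)}$ gives the following.

\begin{cor}\label{corSummand}
In the situation of Theorem \ref{thmMotive}, for every $w\ge4$ the motive $\h^w(A)$ is a summand of $\h^{w-2}(B^2\times A^{w-4})(-1)$.
\end{cor}

\begin{proof}[Proof of Theorem \ref{thmTate}]
Here $k$ is finitely generated. Apply Corollary \ref{corSummand} to $A_{\ol k}$ with $w=4$. We obtain an abelian variety $B$ and correspondences
\[
\iota\colon\h^4(A)(2)\to\h^2(B^2)(1),\qquad\rho\colon\h^2(B^2)(1)\to\h^4(A)(2),\qquad\rho\circ\iota=\mathrm{id}.
\]
All of these are defined over a finite extension $k'/k$.

Let $t\in H^4(A_{\ol k},\Q_\ell(2))^{G_k}$. Then $\iota(t)$ is fixed by $G_{k'}$. By \eqref{eqDivisors}, it is a $\Q_\ell$-linear combination of classes of divisors on $B^2$. Hence $t=\rho(\iota(t))$ is a $\Q_\ell$-linear combination of classes of cycles on $A_{k'}$. Pushing these cycles forward to $A$ and dividing by $[k':k]$ proves the first assertion.

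Let $g=\dim A$. If $g\ge4$, multiplication by the $(g-4)$-th power of an ample class is a Galois-equivariant isomorphism $H^4(2)\to H^{2g-4}(g-2)$, and it sends algebraic classes to algebraic classes. This gives the assertion for cycles of dimension two. If $g\le3$, that assertion is trivial or is \eqref{eqDivisors}.
\end{proof}

\section{Consequences for Chow groups}\label{secChow}

We need two elementary facts about an arbitrary abelian variety $P$. First, $\CH^1(\h^2(P))=\NS(P)_\Q$ and $\CH^1(\h^w(P))=0$ for $w>2$, by the theorem of the cube. Second, $\CH^r(\h^w(P))=0$ for $r>w$, because $\h^w(P)$ is a summand of the motive of a product of $w$ curves.

\begin{proof}[Proof of Corollary \ref{corChow}]
(i) Let $w=4-s>4$. By Corollary \ref{corSummand}, the group $\CH^2(\h^w(A))$ embeds in $\CH^1(\h^{w-2}(P))$ for some $P$. The latter is zero.

(ii) The correspondence $\iota$ embeds $\CH^2(\h^4(A))$ in $\NS(B^2)_\Q$. Correspondences preserve numerical triviality, and $\NS(B^2)_\Q$ has no nonzero numerically trivial element.

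(iii) By (i) and (ii), a numerically trivial class is a sum $z_3+z_2$ with $z_w\in\CH^2(\h^w(A))$. Smash-nilpotent classes form a subgroup, so we treat the two terms separately, as in \cite{KS}. The class $z_3$ is a morphism from an evenly to an oddly finite-dimensional motive, so it is smash-nilpotent \cite{Kimura}. The class $z_2$ is the image under a correspondence of an element of $\CH^2(\h^1(C)^{\otimes2})$ for some curve $C$. That element is a zero-cycle of degree zero on $C\times C$. So $z_2$ is algebraically trivial, and hence smash-nilpotent \cite{Voevodsky}.

(iv) We have $\CH^g_{(s)}(A)=\CH^g(\h^{2g-s}(A))\cong\CH^s(\h^s(A))$. For $s\ge4$, Corollary \ref{corSummand} embeds this group in $\CH^{s-1}(\h^{s-2}(P))=0$.
\end{proof}

\section{The generic cubic polynomial}\label{secGeneric}

In this section we prove Theorem \ref{thmAdjoint}. Fix $n\ge3$, and put $N=p^n$ and $d=N+1$. Let $\mathcal{E}$ be the set of integers $0<e<d$ which are prime to $p$ and have weight at most three. Let $T$ be the affine space over $\F_p$ with coordinates $(t_e)_{e\in\mathcal{E}}$, and let $K$ be its function field. Set
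\[
f=x^d+\sum_{e\in\mathcal{E}}t_ex^e,\qquad C=C_f,\qquad J=J_f.
\]
Cohomology is taken over $\ol K$, with coefficients in $\ol{\Q}_\ell$. A class is \textbf{algebraic} if it lies in the $\ol\Q_\ell$-span of cycles over $\ol K$. We omit Tate twists when they play no role.

Fix a nontrivial character $\psi$ of $\F_p$. Then $H^1(C)=\bigoplus_{a\in\F_p^\times}V_a$, where $\F_p$ acts on $V_a$ through $\psi^a$. Each $V_a$ has dimension $N$ and is dual to $V_{-a}$. It is the generic fiber of a lisse sheaf on $T$, pure of weight one. Up to replacing $a$ by $-a$, the Frobenius trace of this sheaf at $t\in T(\F_q)$ is $-S_a(t)$, where
\[
S_a(t)=\sum_{x\in\F_q}\psi\bigl(a\Tr f_t(x)\bigr).
\]
Let $G$ be the identity component of the geometric monodromy group of $H^1(C)$. It is semisimple \cite{Deligne}.

\subsection{Monodromy}

We use Larsen's alternative \cite{KatzLarsen}, in the following form. Let $H\subseteq\GL(V)$ be a reductive group with $\dim V\ge4$, and put $\mu=\dim\End_H(V\otimes V)$.
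\begin{itemize}
\item If $\mu=2$, then $H\supseteq\SL(V)$ or $H$ is finite modulo scalars.
\item If $H\subseteq\Sp(V)$ and $\mu=3$, then $H=\Sp(V)$ or $H$ is finite.
\end{itemize}

\begin{lem}\label{lemMonodromy}
For $p$ odd, $G$ maps onto $\SL(V_a)$ for each $a$. For $p=2$, we have $G=\Sp(V_1)$.
\end{lem}

\begin{proof}
We use the method of moments of \cite{KatzLarsen}. Let $H$ be the geometric monodromy group of $V_a$. By the trace formula and purity,
\[
\mu=\limsup_{q\to\infty}\frac{1}{q^2\,|T(\F_q)|}\sum_{t\in T(\F_q)}|S_a(t)|^4.
\]
By orthogonality of characters, the average of $|S_a(t)|^4$ is the sum of $\psi(a\Tr(x_1^d+x_2^d-x_3^d-x_4^d))$ over the solutions in $\F_q^4$ of
\[
x_1^e+x_2^e=x_3^e+x_4^e\qquad(e\in\mathcal{E}).
\]
For $p$ odd, the equations with $e=1,2$ force $\{x_1,x_2\}=\{x_3,x_4\}$. The average is then $2q^2-q$, so $\mu=2$. For $p=2$, the equations with $e=1,3$ give $(x_1+x_2)(x_2+x_3)(x_3+x_1)=0$, so the $x_i$ are equal in pairs. The average is then $3q^2-2q$, so $\mu=3$.

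The identity component of $H$ is semisimple, so it remains only to show that $H$ is infinite. If it were finite, the slopes of $V_a$ would be the same at all closed points of $T$. At $t=0$ they all equal $1/2$, by Lemma \ref{lemQuadratic}. We now find a point where they do not.

Let $\lambda_1,\lambda_2,\lambda_3$ be a basis of the $\F_p$-linear forms $\F_{p^3}\to\F_p$, and consider the function
\[
\varphi=\lambda_1\lambda_2\lambda_3-\Tr(x^d)\colon\F_{p^3}\to\F_p.
\]
It is a polynomial of degree at most three in $x,x^p,x^{p^2}$, without constant term. If $\Tr\theta=1$, then $\varphi=\Tr(\theta\varphi)$. Using the rules $x^{p^3}=x$ and $\Tr(u^p)=\Tr(u)$, we can rewrite this as $\varphi=\Tr(\sum_{e\in\mathcal{E}}t_ex^e)$ with $t\in T(\F_{p^3})$. Here we use that $p^3<d$. At this point $t$,
\[
S_a(t)=\sum_{\lambda\in\F_p^3}\psi(a\lambda_1\lambda_2\lambda_3)=p(2p-1).
\]
This is not divisible by $p^{3/2}$, so some slope at $t$ is less than $1/2$.
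\end{proof}

\begin{lem}\label{lemPairings}
Every $G$-invariant class in $H^1(C)\otimes H^1(C)$ is algebraic.
\end{lem}

\begin{proof}
Pass to a connected finite \'etale cover of $T$ on which the geometric monodromy group is $G$. There, the $G$-invariants in $H^1(C)^{\otimes2}(1)$ form a geometrically constant sheaf. At a point above $t=0$ the Jacobian is supersingular, so a power of Frobenius acts trivially on the fiber. The invariant classes are therefore Tate classes over a finite extension of $K$. Now apply \eqref{eqDivisors} to $J\times J$.
\end{proof}

\subsection{Determinants}

For $p$ odd we must also account for the determinant of $V_a$, which has odd degree $N$. We use a symmetric power of the curve, as in Schoen's construction of Weil classes \cite{Schoen}.

\begin{lem}\label{lemDet}
Let $p$ be odd. Then $(\bigwedge^NV_a)\otimes H^1(E)\subset H^{N+1}(C^N\times E)$ consists of algebraic classes.
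\end{lem}

\begin{proof}
Write $d=2m$. Let $D'$ be the curve $z^p-z=-w^2/2$, and let $V'_a\subset H^1(D')$ be the $\psi^a$-eigenspace, which is a line. The curve $D'$ is supersingular, so by (M4) every linear map $H^1(D')\to H^1(E)$ is algebraic. It therefore suffices to show that each line
\[
L_a=\Bigl(\bigwedge\nolimits^NV_a\Bigr)\otimes V'_a\subset H^{d}(C^N\times D')
\]
is spanned by an algebraic class.

Let $U=X_f^N\times X_{-w^2/2}$. Let $\Gamma$ be the semidirect product of the symmetric group $\mathfrak{S}_N$ with the kernel of the sum map $\F_p^{N+1}\to\F_p$. Then $U/\Gamma=X_\Phi$, where
\[
\Phi=\sum_{i=1}^Nf(x_i)-w^2/2
\]
is regarded as a polynomial in $w$ and the elementary symmetric functions $\sigma_1,\dots,\sigma_N$ of the $x_i$. By the K\"unneth formula, pullback identifies the $\psi^a$-eigenspace of $H^*_c(X_\Phi)$ with $L_a$.

Give $\sigma_j$ degree $j$. Then $\sum f(x_i)$ has degree at most $d$, and its part of degree $d$ is $\sum x_i^d$. By Newton's identities, the coefficient of $\sigma_j\sigma_{d-j}$ in $\sum x_i^d$ is $d$ for $j<m$, and the coefficient of $\sigma_m^2$ is $d/2$. Since $d\equiv1\bmod p$, we obtain
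\[
\Phi=\sum_{j=1}^{m-1}\sigma_{d-j}(\sigma_j+r_j)+\tfrac12(\sigma_m+r)^2-\tfrac12w^2+r'.
\]
Here $r_j$ is a polynomial in $\sigma_1,\dots,\sigma_{j-1}$, and $r,r'$ are polynomials in $\sigma_1,\dots,\sigma_{m-1}$.

For $j<m$ put $v_j=\sigma_j+r_j$. These generate the same polynomial ring as $\sigma_1,\dots,\sigma_{m-1}$, so we may write $r'=r'_0+\sum_{j<m}v_jr'_j$, with $r_0'$ constant and the other $r'_j$ in that ring. Put
\[
u_j=\sigma_{d-j}+r'_j\quad(j<m),\qquad u_m=\tfrac12(\sigma_m+r+w),\qquad v_m=\sigma_m+r-w.
\]
Then $(u,v)$ is a system of coordinates on $\A^{2m}$. After a translation in $z$, the variety $X_\Phi$ has the equation
\[
z^p-z=u_1v_1+\dots+u_mv_m.
\]

For fixed $v\neq0$ the right side is a nonzero linear form in $u$. So the $\psi^a$-eigenspace of the compactly supported cohomology of the open set $\{v\ne0\}$ vanishes. The closed set $\{v=0\}$ consists of $p$ copies of $\A^m$, permuted transitively by $\F_p$. It follows that integration over one copy $Z$ is nonzero on the $\psi^a$-eigenspace of $H^{2m}_c(X_\Phi)$.

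Let $Z'\subset C^N\times D'$ be the closure of a component of the preimage of $Z$ in $U$ which dominates $Z$. Then $[Z']$ pairs nontrivially with $L_a$. Under Poincar\'e duality, the component of $[Z']$ in $L_{-a}$ is therefore nonzero. The projector onto $L_{-a}$ lies in the group algebra of $\F_p^{N+1}\rtimes\mathfrak{S}_N$, so this component is algebraic. As $a$ was arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thmAdjoint}}

\begin{prop}\label{propInvariants}
For all $i,j\ge0$ with $i+j$ even, every $G$-invariant class in $H^1(C)^{\otimes i}\otimes H^1(E)^{\otimes j}$ is algebraic.
\end{prop}

\begin{proof}
The group $G$ acts trivially on $H^1(E)$, and all of $H^1(E)^{\otimes2}$ is algebraic. For $p=2$, the invariants of $\Sp(V_1)$ are generated by the symplectic form, and we are done.

Let $p$ be odd. By Lemma \ref{lemMonodromy}, the simply connected cover of $G$ is a product of copies of $\SL_N$. Each $V_a$ is the standard representation of one factor, or its dual. By the first fundamental theorem of invariant theory, the invariants in $H^1(C)^{\otimes i}$ are spanned, up to permutation of the factors, by tensor products of two kinds of classes:
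\begin{enumerate}[(a)]
\item invariants in $H^1(C)^{\otimes2}$;
\item images of a generator of $\bigwedge^NV_a$ under a tensor product of $G$-isomorphisms $V_a\to V_{b}$.
\end{enumerate}
By Lemma \ref{lemPairings}, the classes in (a) and the isomorphisms in (b) are algebraic.

Let $\delta$ and $\delta'$ be classes as in (b). By Lemma \ref{lemDet}, $\delta\otimes\epsilon$ and $\delta'\otimes\epsilon'$ are algebraic for all $\epsilon,\epsilon'\in H^1(E)$. Contracting $\epsilon$ against $\epsilon'$ shows that $\delta\otimes\delta'$ is algebraic too. Since $N$ is odd and $i+j$ is even, the number of factors of type (b) has the same parity as $j$. So these factors and the factors from $H^1(E)$ can be grouped into algebraic pairs.
\end{proof}

Let $M_0$ be the summand of $\h^1(C)\otimes\h^1(C)$ fixed by the diagonal action of $\F_p$. In the notation of \eqref{eqDecomp}, with $g=f$ and $k=\ol K$, we have
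\[
M_0\otimes\h^1(D)=\bigoplus_{a\in\F_p^\times}M_{a,-a}.
\]
Proposition \ref{propKey} applies to each summand with $c=1$. Hence there is an abelian variety $B$ with
\begin{equation}\label{eqB}
M_0\otimes\h^1(E)\cong\h^1(B)(-1).
\end{equation}
Choose a finite extension of $K$ over which $E$, $B$ and this isomorphism are defined. As a representation of $G$,
\[
H^1(B)\cong\bigoplus_{a\in\F_p^\times}\End(V_a)\otimes H^1(E).
\]
Part (i) now follows from Lemma \ref{lemMonodromy}.

For (ii), let $t$ be a Tate class on a power of $B$. It is fixed by $G$. By \eqref{eqB}, the even cohomology of a power of $B$ is a direct summand, through algebraic correspondences, of a sum of spaces $H^1(C)^{\otimes i}\otimes H^1(E)^{\otimes j}$ with $i$ and $j$ even. So $t$ is algebraic by Proposition \ref{propInvariants}. The cycles descend to the ground field as in the proof of Theorem \ref{thmTate}. The same argument shows that every $G$-invariant class of even degree on a power of $B$ is algebraic.

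For (iii), write the $\g$-isotypic part of $H^1(B)$ as $\g\otimes W$, and let $\kappa$ be the Killing form of $\g$. Let the orthogonal group $\mathrm{O}(\g,\kappa)$ act on $\g\otimes W$ through the first factor, and trivially on the other isotypic parts. By Schur's lemma, it fixes every $G$-invariant in $H^1(B)^{\otimes2}$. It therefore fixes all products of divisor classes on $B^4$.

Identify $\g$ with its dual by means of $\kappa$, and let $\tau\in\g^{\otimes4}$ be the tensor
\[
\tau(x_1,x_2,x_3,x_4)=\kappa([x_1,x_2],[x_3,x_4]).
\]
As an endomorphism of $\bigwedge^2\g$, it has rank $\dim\g$, which is strictly between $0$ and $\dim\bigwedge^2\g$. The group $\mathrm{O}(\g,\kappa)$ acts irreducibly on $\bigwedge^2\g$, so it does not fix $\tau$. Thus for nonzero $\omega\in W^{\otimes4}$, the class
\[
\tau\otimes\omega\in H^1(B)^{\otimes4}\subset H^4(B^4)
\]
is not in the span of products of divisor classes. It is fixed by $G$, hence algebraic, and so it lies in the span of the Tate classes after a finite extension of the ground field. This proves (iii), and with it Theorem \ref{thmAdjoint}. \qed

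\end{document}
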